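\documentclass[a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\Sp{\mathbb{S}^{d-1}}
\def\E{\mathcal{E}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\HH{\mathcal{H}^{d-1}}
\def\eps{\varepsilon}
\def\p{\varphi}
\def\Div{\textup{div}\,}
\def\sd{\triangle}

\begin{document}

\title{Plane-like minimizers in generic media:\\ foliation or hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a smooth periodic elliptic surface energy in dimension two or three, multiplied by a generic smooth periodic weight. We prove that, in almost every direction, the plane-like minimizers either foliate the space or form a uniformly hyperbolic lamination with a single gap up to integer translations. The directions of the second kind form an open set. On it the Hessian of the stable norm vanishes almost everywhere, and the Wulff shape consists of rational facets up to a set of dimension $d-2$. In dimension two, for a randomly chosen weight, the facets and the points with a foliated normal direction fill almost all of the boundary of the Wulff shape. This is the complete devil's staircase predicted by Aubry.
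\end{abstract}

\section{Introduction}

This paper is about laminations of plane-like minimizers which have gaps, and about their effect on the homogenized surface tension. Consider an energy
\[
\E(E)=\int_{\partial^*E}F(x,\nu)\,d\HH ,
\]
with $F$ periodic in $x$ and elliptic in $\nu$. Caffarelli and de la Llave \cite{CDLL} constructed plane-like minimizers in every direction $p$. Their mean energy is the stable norm $\p(p)$, the support function of the Wulff shape $W$ of the medium. The first derivatives of $\p$ were described by Chambolle, Goldman and Novaga \cite{CGN}, after Mather \cite{Mat}, Senn \cite{Senn} and Auer and Bangert \cite{AB} in related settings. In a rational direction, $W$ has a facet exactly when the periodic minimizers leave a gap. In a totally irrational direction, $\p$ is differentiable whether or not there is a gap. For almost every direction, therefore, that theory does not tell laminations from foliations. Nor does it say how much of $\partial W$ the facets cover.

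Two extreme regimes are understood. In a nearly homogeneous medium, Diophantine directions carry smooth foliations \cite{Mo}. In strongly heterogeneous one-dimensional models, the minimizers form hyperbolic Cantor sets \cite{Go}. Aubry \cite{Au} proposed, for the Frenkel--Kontorova chain, that the second regime takes over as soon as gaps open: the ground states should then be uniformly stable, and the rational plateaux should form a complete devil's staircase. We establish this picture for generic media, with no smallness or largeness assumption. Let $d\in\{2,3\}$, let $F$ be any smooth elliptic integrand, and replace it by $a(x)F$, where $a$ belongs to a suitable residual set of smooth positive periodic functions. Our main results are the following (Theorems \ref{thmhyp}, \ref{main} and \ref{stair}).
\begin{itemize}
\item For almost every $p$, either the plane-like minimizers foliate $\R^d$, or $p$ is \emph{hyperbolic}: their second variation is uniformly positive, and there is only one gap up to integer translations.
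\item The hyperbolic directions form an open set, on which $D^2\p=0$ almost everywhere. Hence almost every direction in which $\p$ has nonzero Hessian is foliated.
\item The part of $\partial W$ with hyperbolic normals is a union of rational facets and of a set of Hausdorff dimension at most $d-2$.
\item If $d=2$ and $a$ is chosen at random, then almost every point of $\partial W$ lies on a rational facet or has a foliated normal direction.
\end{itemize}
In particular, the first three statements hold for a generic metric in each conformal class on the two- and three-dimensional torus.

Our approach starts from the cell formula of Chambolle and Thouroude \cite{CT}, which shows that $\p(p)$ is a concave function of the weight. It is therefore twice differentiable at almost every point of any line of weights. This says that a small perturbation of the medium cannot gain much energy. Now, when the lamination has a gap, there is a perturbation which pushes all the leaves to the same side, the opposite push being hidden in the gap. A soft deformation of the leaves would then gain too much. The difficulty is that hyperbolicity is a uniform property, while a soft spot may be very rare. We overcome it by cutting and pasting leaves. On a ball of radius $R$ this costs a factor $R^{-9/4}$, whereas a configuration of that size recurs with frequency about $R^{1-d}$. The gain can be iterated because $d-1<9/4$. It shows that a soft spot on one leaf is reproduced, with high accuracy, on a set of leaves which is too large to be compatible with the second derivative bound.

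The use of first derivatives of a concave function to obtain generic uniqueness goes back to Ma\~n\'e \cite{Mane}; see also \cite[App.~B]{CGN}. Second derivatives were used by Khanin and Zhang \cite{KZ} to prove hyperbolicity of minimizers for randomly forced Lagrangians, where independence in time is available. The closest earlier result is due to Le Calvez \cite{LC}: for a generic twist map, the Aubry--Mather sets are hyperbolic for an open dense set of rotation numbers. That set is a union of neighborhoods of the rationals, and no control on its measure is given. Contreras, Figalli and Rifford \cite{CFR} proved generic hyperbolicity of the Aubry set on surfaces, for one cohomology class and in the $C^2$ topology. For curves, several consequences of hyperbolicity are known: it is equivalent to a spectral gap \cite{AMB}, it forces Cantor sets of dimension zero \cite{Mac}, and it makes the stable norm exponentially flat \cite{KS}. The number of gaps was studied in the strongly heterogeneous limit in \cite{BM}. In higher dimension, the existence and genericity of gaps are treated in \cite{Ba,FM}; for recent work on minimal foliations of tori see \cite{Ng1,Ng2,MNS}. To our knowledge, a dichotomy for almost every direction is new already for geodesics on the two-torus.

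The paper is organized as follows. Section \ref{secnot} collects known facts and defines hyperbolic directions. Section \ref{secloc} contains the two basic estimates. In Section \ref{secgap} we prove that a gap and a second derivative bound imply hyperbolicity. Section \ref{sechyp} describes $\p$ near a hyperbolic direction, and Section \ref{secmain} contains the main theorems. Examples and remaining questions are in Section \ref{secex}, and an elementary arithmetic lemma is proved in Appendix \ref{app}.

\section{Notation and main assumptions}\label{secnot}

\subsection{Basic notation}
Throughout, $d\in\{2,3\}$ and $\T=\R^d/\Z^d$. The letter $k$ always denotes an element of $\Z^d$. A vector $p\neq0$ is \emph{rational} if $p\in\R\cdot\Z^d$, and \emph{totally irrational} if $p\cdot k\ne0$ for all $k\neq0$. We fix $\vartheta\in C_c^\infty(B_1)$ with $\vartheta\geq 0$ and $\sum_k\vartheta(\cdot-k)=1$.

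We say that $R\geq1$ is a \emph{good scale} for $p\in\Sp$ if
\begin{equation}\label{good}
|p\cdot k|>2t\quad\text{whenever }0<|k|\le4R,\qquad\text{where } t:=R^{-17/8}.
\end{equation}
The letter $t$ always has this meaning. We denote by $\D$ the set of unit vectors which have arbitrarily large good scales. They are totally irrational. By Lemma \ref{arith}, $\D$ has full measure in $\Sp$, and for $d=2$ it contains all irrational directions.

\subsection{Plane-like minimizers and the stable norm}
An \emph{integrand} is a smooth positive function $F$ on $\T\times(\R^d\setminus\{0\})$, one-homogeneous in the second variable, such that $F(x,\cdot)-c|\cdot|$ is convex for some $c>0$. We use the $C^\infty$ topology on integrands. We do not assume that $F$ is even, so that a smooth volume term can be absorbed into $F$ as in \cite[\S2.5]{CGN}.

Sets are oriented by their inner normal $\nu$. If $E\sd E'$ is bounded, $\E(E')-\E(E)$ denotes the difference of the energies in any larger ball. The set $E$ is a Class A minimizer if this difference is always nonnegative. For $V\in C^\infty(\T)$ we write $\E_V$ for the functional with density $VF$. The stable norm and the Wulff shape are
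\begin{equation}\label{cell}
\p_F(p)=\min_{v\in BV(\T)}\int_\T F(x,p+Dv),\qquad
W=\{\xi:\ \xi\cdot q\le\p_F(q)\ \ \forall q\}.
\end{equation}
The face of $W$ with outer normal $p$ is the subdifferential $\partial\p(p)$.

For $p\neq 0$, let $\B(p)$ be the family of Class A minimizers $E\ne\emptyset,\R^d$ with the Birkhoff property in the direction $p$. This means that for every $k$ one of the sets $E$, $E+k$ contains the other, and that $E+k\subset E$ if $p\cdot k>0$. We identify minimizers with their open representatives, call their boundaries \emph{leaves}, and set
\[
\Lambda(p):=\bigcup_{E\in\B(p)}\partial E .
\]
We use the following known facts. The numbering of \cite{CGN} is that of the arXiv version.

\begin{proposition}\label{known}
\begin{itemize}
\item[(a)] Each $E\in\B(p)$ lies between two half-spaces with inner normal $p$, whose distance is bounded in terms of the upper and lower bounds of $F$. Its boundary is smooth and connected. Distinct nested elements of $\B(p)$ have disjoint boundaries.
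\item[(b)] Let $F_j\to F$, $p_j\to p\ne0$, and let $E_j\in\B(p_j)$ for the integrand $F_j$. A subsequence converges in $L^1_{\rm loc}$ to $\emptyset$, to $\R^d$, or to an element of $\B(p)$. The boundaries converge locally in the Hausdorff sense and smoothly, with multiplicity one.
\item[(c)] Let $v$ minimize \eqref{cell} and $u=p\cdot x+v$. For every $s$, the sets $E_s:=\{u>s\}$ and $\{u\ge s\}$ belong to $\B(p)$. There is a bounded periodic field $z$ with $\Div z=0$ such that $[z,D\chi_E]\le F(x,D\chi_E)$ for all sets $E$ of locally finite perimeter, with equality for all the $E_s$.
\item[(d)] If $p$ is totally irrational, $\B(p)$ is totally ordered by inclusion.
\end{itemize}
\end{proposition}

Here $[z,D\chi_E]$ is the measure $\Div(\chi_Ez)$. For (a), see \cite[Lemma 4.13, Cor.~4.16, Prop.~3.4]{CGN}; smoothness is due to \cite{ASS} and uses $d\le3$. Point (b) combines \cite[Prop.~3.2]{CGN} with the regularity theorem of \cite{ASS,SS}. For (c) and (d), see \cite{CT} and \cite[Prop.~4.5, Cor.~4.20]{CGN}.

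By (b), $\Lambda(p)$ is closed, and the set of pairs $(F,p)$ for which $\Lambda(p)$ misses a given compact set is open. We say that $p$ \emph{has a gap} if $\Lambda(p)\neq\R^d$. If $p$ is totally irrational and has no gap, the leaves are pairwise disjoint and cover $\R^d$; we then say that $p$ is \emph{foliated}. For totally irrational $p$, each $A\in\B(p)$ has a \emph{level} $\ell$, characterized by
\[
\{u>\ell\}\subset A\subset\{u\ge\ell\}.
\]
Note also that $E_s+k=E_{s+p\cdot k}$.

\subsection{Graphs and second variation}
By Proposition \ref{known}(b) the leaves have uniformly bounded geometry, and their area in a ball of radius $R\ge1$ is at most $CR^2$. The constants in this subsection are uniform in the direction and locally uniform in $F$.

Let $\Sigma=\partial E$ be a leaf. There is $r_0\in(0,1/4)$ such that $(y,\tau)\mapsto y+\tau\nu(y)$ is a diffeomorphism on $\Sigma\times(-r_0,r_0)$. For a small Lipschitz function $f$, we denote by $E[f]$ the set obtained from $E$ by replacing $\{\tau>0\}$ with $\{\tau>f(y)\}$ in this neighborhood. Its energy is $\int_\Sigma L(y,f,\nabla f)$, with $L$ smooth. The second variation at $f=0$ is
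\[
Q_E(f,g)=\int_\Sigma H\nabla f\cdot\nabla g+\beta\cdot\nabla(fg)+\kappa fg,
\]
with bounded coefficients and $H$ symmetric and uniformly positive definite. We write $Q_E(f)=Q_E(f,f)$, which is nonnegative for compactly supported $f$. The product rule gives
\begin{equation}\label{prod}
Q_E(\eta f,\zeta f)=Q_E(f,\eta\zeta f)+\int_\Sigma f^2\,H\nabla\eta\cdot\nabla\zeta .
\end{equation}
If $E[f]$ is stationary on the support of $\zeta$, subtracting the Euler--Lagrange equations of $f$ and $0$ gives
\begin{equation}\label{EL}
|Q_E(f,\zeta)|\le C\int_\Sigma(|f|+|\nabla f|)^2(|\zeta|+|\nabla\zeta|).
\end{equation}
Let $N(y):=\nabla_\nu F(y,\nu(y))$, so that $N\cdot\nu=F(y,\nu)$. Since $\Sigma$ is stationary for $F$, the first variation of $\E_V$ is
\begin{equation}\label{firstvar}
\frac{d}{d\sigma}\Big|_{\sigma=0}\E_V(E[\sigma g])=\int_\Sigma g\,N\cdot\nabla V .
\end{equation}

\begin{lemma}\label{graph}
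There are $\delta_0,C>0$ with the following property. Let $E\in\B(p)$, $E'\in\B(p')$ and $|(E\sd E')\cap B_3(x)|\le\delta_0$. Then $E'=E[f]$ in $B_2(x)$, for a smooth function $f$ on $\partial E\cap B_{5/2}(x)$ such that
\[
|f(y)|+|\nabla f(y)|\le C\,|(E\sd E')\cap B_{1/4}(y)| .
\]
If $E'\subset E$, then $f\ge0$ and $|\nabla f|\le Cf$.
\end{lemma}
\begin{proof}
By Proposition \ref{known}(b), if $\delta_0$ is small then $f$ exists on $\partial E\cap B_{2.9}(x)$ and is as small as we wish in $C^3$. As a difference of two solutions of the Euler--Lagrange equation, it solves a linear uniformly elliptic equation with coefficients bounded in $C^1$. The claims follow from interior estimates and Harnack's inequality \cite{GT}.
\end{proof}

\begin{lemma}\label{cutoff}
Let $w\geq2$, and let $m_i\ge0$, $i_0\le i<i_0+w$, satisfy $\sum_i m_i\le\mu$. There is a smooth nonincreasing $\eta$, equal to $1$ on $(-\infty,i_0]$ and to $0$ on $[i_0+w,\infty)$, such that $|\eta'|\le4/w$ and
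\[
\sum_i m_i^2\max_{[i,i+1]}|\eta'|^2\le64\,\mu^2w^{-3}.
\]
\end{lemma}
\begin{proof}
At least half of the indices satisfy $m_i\le2\mu/w$. Let $\eta$ decrease by equal amounts on the corresponding intervals and be constant on the others.
\end{proof}

\subsection{Hyperbolic directions}
Let $B$ be a closed ball disjoint from $\Lambda(p)$. We call the translates $B+k$ \emph{holes}. Each hole is contained in, or disjoint from, any given $E\in\B(p)$. The \emph{code} of $E$ is the set $\{k:\ B+k\subset E\}$.

\begin{definition}\label{defhyp}
The direction $p$ is hyperbolic if:
\begin{itemize}
\item[(H1)] there is $\lambda>0$ such that $Q_E(f)\ge\lambda\int_{\partial E}f^2$ for all $E\in\B(p)$ and all compactly supported Lipschitz $f$;
\item[(H2)] there is a closed ball $B$ disjoint from $\Lambda(p)$ such that distinct elements of $\B(p)$ have distinct codes.
\end{itemize}
\end{definition}

For totally irrational $p$, (H2) says that there is a hole between any two leaves. In particular all gaps are translates of one of them.

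\begin{lemma}\label{local}
Assume that (H2) holds for $(F_0,p_0)$. For every $\delta>0$ there are $R_\delta$ and a neighborhood of $(F_0,p_0)$ with the following property. Let $(F,p)$ and $(F,p')$ lie in this neighborhood, and let $E\in\B(p)$, $E'\in\B(p')$ have codes which agree on $\{|k-x|\le R_\delta\}$. Then $|(E\sd E')\cap B_3(x)|\le\delta$.
\end{lemma}
\begin{proof}
Otherwise, after integer translations, Proposition \ref{known}(b) produces two distinct elements of $\B(p_0)\cup\{\emptyset,\R^d\}$ with the same code. The code of an element of $\B(p_0)$ is neither empty nor $\Z^d$, so this contradicts (H2).
\end{proof}

\section{Local competitors}\label{secloc}

\subsection{Nondegenerate directions}

\begin{definition}
A function $V\in C^\infty(\T)$ is tame at $p$ if there is $K$ such that, for all small $\eps$,
\begin{equation}\label{tame}
\p_{(1+\eps V)F}(p)+\p_{(1-\eps V)F}(p)-2\p_F(p)\ge-K\eps^2 .
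\end{equation}
The direction $p$ is nondegenerate if the tame functions are dense in $C^1(\T)$.
\end{definition}

Multiples of tame functions are tame. The next result turns \eqref{tame} into an inequality for compactly supported modifications of the leaves. We fix $u$ and $E_s$ as in Proposition \ref{known}(c).

\begin{proposition}\label{ineq}
Let $V$ be tame at $p\in\Sp$. There is $C=C(F,p,V)$ with the following property. Let $R$ be a good scale and $I$ an interval of length at most $t$. Let $(E_s^*)_{s\in I}$ be a measurable family of sets with uniformly bounded perimeter in $B_R(x_0)$, such that $E^*_s\sd E_s\Subset B_R(x_0)$. Then
\[
e:=\int_I\big(\E(E_s^*)-\E(E_s)\big)\,ds,\qquad
\Delta:=\int_I\big(\E_V(E_s^*)-\E_V(E_s)\big)\,ds
\]
satisfy $|\Delta|\le C(\sqrt e+e)$.
\end{proposition}
\begin{proof}
Let $F_\eps=(1+\eps V)F$ and $m=\int_\T VF(x,Du)$. Testing \eqref{cell} with $u$ gives $\p_{F_{-\eps}}(p)\le\p_F(p)-\eps m$. Together with \eqref{tame}, this yields some $\eps_0>0$ such that
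\begin{equation}\label{lower}
\p_{F_\eps}(p)\ge\p_F(p)+\eps m-K\eps^2\qquad\text{for }|\eps|\le\eps_0 .
\end{equation}
Define
\[
u^*(x):=u(x)+\sum_k\int_I(\chi_{E^*_s}-\chi_{E_s})(x-k)\,ds ,
\]
so that $u^*-p\cdot x$ is periodic. Fix $\sigma\in\R$. By \eqref{good}, the balls $B_R(x_0+k)$ with $\sigma-p\cdot k\in I$ are pairwise disjoint. Let $\widetilde E_\sigma$ be the set equal to $E^*_{\sigma-p\cdot k}+k$ in each of them, and to $E_\sigma$ elsewhere. Then $Du^*=\int_\R D\chi_{\widetilde E_\sigma}\,d\sigma$. By convexity and the coarea formula,
\[
F_\eps(x,Du^*)\le\int_\R F_\eps(x,D\chi_{\widetilde E_\sigma})\,d\sigma=F_\eps(x,Du)+\sum_k\pi(\cdot-k),
\]
where $\pi:=\int_I\big(F_\eps(x,D\chi_{E_s^*})-F_\eps(x,D\chi_{E_s})\big)ds$ is a compactly supported signed measure with $\pi(\R^d)=e+\eps\Delta$. Integrating over a period cell, we obtain
\[
\p_{F_\eps}(p)\le\p_F(p)+\eps m+e+\eps\Delta .
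\]
With \eqref{lower} this gives $|\Delta|\le e/\eps+K\eps$ for $0<\eps\le\eps_0$. We conclude by optimizing in $\eps$.
\end{proof}

\subsection{Cutting and pasting}

\begin{lemma}\label{paste}
Let $\theta\in(0,1/2]$ and let $R$ be large in terms of $\theta$ and $F$. Let $A'\subset A$ belong to $\B(p)$, let $r>0$, and assume that
\[
M:=|(A\setminus A')\cap B_{r+\theta R}(x_0)|\le1 .
\]
There is a smooth function $\eta$ of $|y-x_0|$, with values in $[0,1]$ and $|\nabla\eta|\le1$, which is equal to $1$ inside a spherical shell $S\subset B_{r+\theta R-5}(x_0)\setminus B_{r+5}(x_0)$ and to $0$ outside it, and has the following property.

Every $E\in\B(p)$ with $A'\subset E\subset A$ has the form $A[f]$ near $S$. Let $E^*$ be the set equal to $A$ inside $S$, to $A[(1-\eta)f]$ near $S$, and to $E$ outside $S$. Then, with $C=C(F,\theta)$,
\begin{equation}\label{cost}
\E(E^*)-\E(E)\le CM^2R^{-9/4},\qquad \int_{\partial A}f^2|\nabla\eta|\le CM^2R^{-3/2}.
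\end{equation}
\end{lemma}
\begin{proof}
For integers $i\in[r+10,r+\theta R-10]$ set
\[
m_i:=\big|(A\setminus A')\cap\{i-5\le|x-x_0|\le i+6\}\big| .
\]
Their sum is at most $CM$. Let $w=\lfloor R^{1/4}\rfloor$. There are $w$ consecutive indices $i_0\le i<i_0+w$ over which $\sum m_i\le\mu:=CMw/R$. Let $S=\{i_0\le|x-x_0|\le i_0+w\}$, and let $\eta$ be given by Lemma \ref{cutoff}. For $R$ large we have $\mu\le\delta_0$, so Lemma \ref{graph} gives $E=A[f]$ within distance $2$ of $S$. On $\Sigma_i:=\partial A\cap\{i\le|y-x_0|\le i+1\}$ it also gives
\[
\sup_{\Sigma_i}\,(f+|\nabla f|)+\int_{\Sigma_i}(f+|\nabla f|)\le Cm_i .
\]
Hence $\int f^2|\nabla\eta|\le C\mu^2$, which is the second bound in \eqref{cost}. Moreover, since $M\leq1$,
\begin{equation}\label{two}
\int_{\partial A} f^2|\nabla\eta|^2+\int_{\partial A\cap S}(f+|\nabla f|)^3\le C\Big(\frac{\mu^2}{w^3}+\mu^3\Big)\le CM^2R^{-9/4}.
\end{equation}

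Let $E_*$ be the complementary competitor, equal to $E$ inside $S$, to $A[\eta f]$ near $S$, and to $A$ outside. Since $\E(E_*)-\E(A)\ge0$, we have
\[
\E(E^*)-\E(E)\le\int_{\partial A\cap S}\Big(L[\eta f]+L[(1-\eta)f]-L[0]-L[f]\Big),
\]
where $L[g]=L(y,g,\nabla g)$. Expand $L$ to second order at $0$. The terms of order zero and one cancel, and the remainder is bounded by the cubic term of \eqref{two}. By \eqref{prod}, the quadratic terms add up to
\[
-Q_A\big(\eta f,(1-\eta)f\big)=\int_{\partial A} f^2H\nabla\eta\cdot\nabla\eta-Q_A\big(f,\eta(1-\eta)f\big).
\]
The function $\eta(1-\eta)f$ is supported in $S$, so \eqref{EL} and \eqref{two} conclude the proof.
\end{proof}

\section{Gaps and hyperbolicity}\label{secgap}

The goal of this section is the following criterion, which holds for every integrand.

\begin{theorem}\label{criterion}
Let $p\in\D$ be nondegenerate. If $p$ has a gap, then $p$ is hyperbolic.
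\end{theorem}

We fix such a $p$ and a closed ball $B$ disjoint from $\Lambda=\Lambda(p)$. After a translation of the medium, we may assume that $B$ is centered at the origin and has radius less than $1/2$. The function $u$ is constant on $B$, and we normalize it so that $u=p\cdot k$ on $B+k$.

\begin{lemma}\label{free}
Let $R$ be a good scale, $x_0\in\R^d$, and let $A\in\B(p)$ have level $\ell$. The set $\{|u-\ell|\le t\}\cap B_R(x_0)$ projects injectively to $\T$, and so has measure at most $1$. Moreover, at least one of the sets
\[
A\setminus E_{\ell+t},\qquad\{u\ge\ell-t\}\setminus A
\]
contains no hole $B+k$ with $|k-x_0|\le2R$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{good}. For the same reason, there is at most one $k$ with $|k-x_0|\le2R$ and $|p\cdot k-\ell|\le t$. If $B+k\subset A$ take the second set, and otherwise the first.
\end{proof}

We say accordingly that the \emph{inner} or the \emph{outer} side of $A$ is free. This depends only on the level and the code of $A$. The two cases are exchanged by passing to complements, that is, by replacing $F(x,\nu)$, $p$, $u$, $V$ with $F(x,-\nu)$, $-p$, $-u$, $-V$. We shall therefore only treat the inner one.

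\subsection{Uniqueness of the gap}

\begin{proposition}\label{single}
Property (H2) holds for the ball $B$.
\end{proposition}
\begin{proof}
Suppose that $A'\subsetneq A$ have the same code. Since the numbers $p\cdot k$ are dense, they have the same level $\ell$. Take $x_0=0$. By symmetry, we may assume that the inner side is free along a sequence of good scales $R\to\infty$. Note that $E_\ell\subset A'\subsetneq A$.

Apply Lemma \ref{paste} to the pair $E_{\ell+t}\subset A$, with $r=R/2$ and $\theta=1/2$. It gives sets $E_s^*$, for $s\in I:=(\ell,\ell+t)$, with $E_s\subset E^*_s\subset A$. They depend monotonically on $s$. Consider the periodic function
\[
\rho_R(x):=\frac1t\sum_k\int_I(\chi_{E^*_s}-\chi_{E_s})(x+k)\,ds .
\]
By Lemma \ref{free} we have $0\le\rho_R\le1$, and $\rho_R=1$ on $(A\setminus E_\ell)\cap B_{R/2}$.

Let $G^+$ be the smallest element of $\B(p)$ containing $B$, and $G^-$ the largest one disjoint from $B$. They exist by Proposition \ref{known}(b),(d). Set $G=G^+\setminus G^-$. We claim that $\rho_R=0$ on $G\cap B_{R/2}$. Indeed, suppose that $x$ lies in this set and $x+k\in(A\setminus E_{\ell+t})\cap B_R$. No element of $\B(p)$ lies strictly between $G^-+k$ and $G^++k$, so $A\setminus E_{\ell+t}$ contains $G+k\supset B+k$. Since $|k|\le2R$, this is excluded.

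Let $z$ be as in Proposition \ref{known}(c), and let $V$ be tame. The measure $\pi_s:=F(x,D\chi_{E_s^*})-[z,D\chi_{E_s^*}]$ is nonnegative. Integrating by parts, we see that its mass is $\E(E_s^*)-\E(E_s)$, and that
\[
\E_V(E_s^*)-\E_V(E_s)=\int V\,d\pi_s-\int(\chi_{E^*_s}-\chi_{E_s})\,z\cdot\nabla V .
\]
In the notation of Proposition \ref{ineq} we have $e\le CtR^{-9/4}$, and therefore
\[
\Big|\int_\T\rho_R\,z\cdot\nabla V\Big|\le\frac{C(\sqrt e+e)}{t}\le CR^{-1/16}.
\]
Let $\rho$ be a weak-$*$ limit point of $\rho_R$ in $L^\infty(\T)$. Since $p$ is nondegenerate,
\begin{equation}\label{rho}
\Div(\rho z)=0,\qquad\rho=1\ \text{ on }A\setminus E_\ell,\qquad\rho=0\ \text{ on }G+\Z^d .
\end{equation}

The boundaries of $E_\ell$ and $A$ are disjoint. Hence there is $\zeta\in C_c^\infty(A)$, $\zeta\ge0$, which does not vanish identically on $\partial E_\ell$. Choose $k_j$ with $p\cdot k_j\downarrow\ell$, so that $G^-+k_j\to E_\ell$ in $L^1_{\rm loc}$. The boundaries of $G^+$ and $G^-$ are disjoint as well, so there is a smooth function $\eta_j$ equal to $1$ on $G^-+k_j$ and to $0$ outside $G^++k_j$. Testing \eqref{rho} with $\eta_j\zeta$ gives $\int_{G^-+k_j}\rho z\cdot\nabla\zeta=0$. In the limit, $\int_{E_\ell}\rho z\cdot\nabla\zeta=0$. Using \eqref{rho} again, we find
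\[
0=\int_{A\setminus E_\ell}\rho z\cdot\nabla\zeta=\int_{A\setminus E_\ell}z\cdot\nabla\zeta=\int\zeta\,[z,D\chi_{E_\ell}]=\int_{\partial E_\ell}\zeta F(x,\nu)>0 ,
\]
a contradiction.
\end{proof}

Each point of $\Lambda$ lies on exactly one leaf, so $\nu$ and $N$ are well defined on $\Lambda$. We can now construct a perturbation which pushes all the leaves to the same side.

\begin{lemma}\label{push}
There is a tame function $V$ such that $N\cdot\nabla V\ge1$ on $\Lambda$.
\end{lemma}
\begin{proof}
Let $\delta$ be small and let $R_\delta$ be given by Lemma \ref{local}. Sort the leaves which meet $\overline B_1$ into finitely many classes, according to the restriction of their code to $\{|k|\le R_\delta\}$. This splits $\Lambda\cap\overline B_1$ into pairwise disjoint sets, which are compact by Proposition \ref{known}(b). Choose one minimizer in each class. Let $h$ be a smooth function which coincides, near each of these compact sets, with the signed distance to the boundary of the chosen minimizer, positive inside.

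By Lemmas \ref{local} and \ref{graph}, $|h|+|\nabla h-\nu|\le C\delta$ on $\Lambda\cap\overline B_1$, with $C$ independent of $\delta$. Hence $V_0:=\sum_k(\vartheta h)(\cdot-k)$ satisfies
\[
N\cdot\nabla V_0\ge N\cdot\nu-C\delta=F(x,\nu)-C\delta\qquad\text{on }\Lambda .
\]
For small $\delta$ this is bounded below by a positive constant. It remains to approximate $V_0$ in $C^1$ by a tame function and to multiply by a constant.
\end{proof}

We fix this $V$. In the rest of the section the constants depend on $F$, $p$, $B$ and $V$, but not on $A$, $x_0$ or $R$.

\subsection{Approximation of a leaf by its neighbors}

\begin{proposition}\label{decay}
Let $R$ be a sufficiently large good scale, $x_0\in\R^d$ and $A\in\B(p)$. There is an interval $I$ of length $t/2$ such that
\[
|(A\sd E_s)\cap B_{R/2}(x_0)|\le CR^{-5}\qquad\text{for all }s\in I .
\]
\end{proposition}
\begin{proof}
Let $\ell$ be the level of $A$, and assume that the inner side is free. For $\ell<s\le\ell+t$, the codes of $A$ and $E_s$ agree on $\{|k-x_0|\le2R\}$. Let $\delta$ be a small constant, chosen below, and let $R\ge R_\delta+1$. By Lemmas \ref{local} and \ref{graph}, in $B_{R+1}(x_0)$ we have
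\[
E_s=A[f_s],\qquad 0\le f_s\le C\delta,\qquad|\nabla f_s|\le Cf_s .
\]
For $j=0,\dots,80$ set
\[
r_j=\Big(1-\frac j{160}\Big)R,\qquad s_j=\ell+\Big(1-\frac j{160}\Big)t,\qquad M_j=|(A\setminus E_{s_j})\cap B_{r_j}(x_0)|\le1 .
\]

Fix $j<80$ and apply Lemma \ref{paste} to the pair $E_{s_j}\subset A$, with $r=r_{j+1}$ and $\theta=1/160$. For $s\in I_j:=(s_{j+1},s_j)$ it gives $E^*_s=A[(1-\eta)f_s]$, and
\[
e:=\int_{I_j}\big(\E(E_s^*)-\E(E_s)\big)\,ds\le CtM_j^2R^{-9/4}.
\]
On the other hand, \eqref{firstvar} and a Taylor expansion of the density of $\E_V$ give
\begin{align*}
\E_V(E_s)-\E_V(E_s^*)&\ge\int_{\partial A}\eta f_s\,N\cdot\nabla V-C\int_{\partial A}f_s\big(\eta f_s+f_s|\nabla\eta|\big)\\
&\ge(1-C\delta)\int_{\partial A}\eta f_s-CM_j^2R^{-3/2}.
\end{align*}
We choose $\delta$ so that $C\delta\le1/2$. Since $\eta=1$ on $B_{r_{j+1}+1}(x_0)$ and $E_s\subset E_{s_{j+1}}$, we have $\int\eta f_s\ge cM_{j+1}$. Proposition \ref{ineq} now yields
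\[
t\big(cM_{j+1}-CM_j^2R^{-3/2}\big)\le C\,t^{1/2}M_jR^{-9/8}.
\]
As $t^{-1/2}=R^{17/16}$, this means that $M_{j+1}\le CR^{-1/16}M_j$. Hence $M_{80}\le CR^{-5}$, and we can take $I=(\ell,\ell+t/2)$.
\end{proof}

\subsection{Uniform stability}

\begin{proof}[Proof of Theorem \ref{criterion}]
In view of Proposition \ref{single}, only (H1) remains to be proved. We show that it holds with $\lambda=R^{-5}$, where $R$ is any sufficiently large good scale.

Suppose that this fails for some $A\in\B(p)$, and let $\Sigma=\partial A$. Then some smooth bounded open subset of $\Sigma$ has first Dirichlet eigenvalue $\lambda_1\in[0,R^{-5})$ for the form $Q_A$. Let $\psi\ge0$ be a first eigenfunction, extended by zero and normalized so that $\max\psi=\psi(x_0)=1$. It is a Lipschitz subsolution on $\Sigma$ of a uniformly elliptic equation with bounded coefficients. By the local maximum principle \cite{GT},
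\begin{equation}\label{sub}
\psi(y)\le C\int_{\Sigma\cap B_{1/4}(y)}\psi\qquad\text{for all }y\in\Sigma .
\end{equation}

Let $\eta$ be a cutoff function with values in $[0,1]$, supported in $B_{R/4}(x_0)$, with $|\nabla\eta|\le1$. Set $g=\eta\psi$. By \eqref{prod} and the eigenvalue equation,
\[
Q_A(g)\le C\int_\Sigma\psi^2|\nabla\eta|^2+CR^{-3}.
\]
Since $H$ is uniformly positive, it follows also that $\|g\|_{H^1}^2\le CR^2$.

Let $I$ be the interval given by Proposition \ref{decay}. By Lemma \ref{graph}, for $s\in I$ we have $E_s=A[f_s]$ in $B_{R/3}(x_0)$, with $|f_s|+|\nabla f_s|\le CR^{-5}$. We use the competitors $E^*_s=A[f_s+\sigma g]$ and let $\sigma\downarrow0$. The set $E_s$ is stationary, and the second variations at $f_s$ and at $0$ differ by at most $CR^{-5}\|g\|^2_{H^1}$. Hence, uniformly in $s$,
\[
\E(E_s^*)-\E(E_s)\le C\sigma^2\Big(\int_\Sigma\psi^2|\nabla\eta|^2+R^{-3}\Big)+o(\sigma^2).
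\]
By \eqref{firstvar}, applied on the leaf $\partial E_s$, and by Lemma \ref{push},
\[
\E_V(E_s^*)-\E_V(E_s)\ge\frac\sigma2\int_\Sigma g+o(\sigma).
\]
We insert these bounds in Proposition \ref{ineq} and obtain
\begin{equation}\label{linear}
\Big(\int_\Sigma\eta\psi\Big)^2\le\frac Ct\Big(\int_\Sigma\psi^2|\nabla\eta|^2+R^{-3}\Big).
\end{equation}

For $j=0,\dots,5$ set $r_j=(1-j/10)R/4$ and $M_j=\int_{\Sigma\cap B_{r_j}(x_0)}\psi$. Let $m_i$ be the integral of $\psi$ over $\Sigma\cap\{i-1\le|y-x_0|\le i+2\}$. By \eqref{sub}, the integral of $\psi^2$ over $\Sigma\cap\{i\le|y-x_0|\le i+1\}$ is at most $Cm_i^2$. Apply Lemma \ref{cutoff} to the integers $i\in[r_{j+1},r_j-3]$, with $\mu=CM_j$. It gives a cutoff function equal to $1$ on $B_{r_{j+1}}(x_0)$ such that $\int\psi^2|\nabla\eta|^2\le CM_j^2R^{-3}$. Then \eqref{linear} becomes
\[
M_{j+1}^2\le CR^{-7/8}(M_j^2+1).
\]
Since $M_0^2\le CR^4$, five steps give $M_5^2\le CR^{-3/8}$. But $M_5\ge c>0$, by \eqref{sub} at $x_0$. This is a contradiction for large $R$.
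\end{proof}

\section{The stable norm near a hyperbolic direction}\label{sechyp}

No genericity is needed in this section. We first show that a minimizer depends on its code in an exponentially local way.

\begin{proposition}\label{expo}
Let $p_0$ be hyperbolic for $F_0$, with ball $B$. There are a neighborhood $\mathcal U$ of $(F_0,p_0)$ and constants $c,C>0$ such that every $(F,p)\in\mathcal U$ is hyperbolic with the same ball. Moreover, if $(F,p),(F,p')\in\mathcal U$ and the codes of $E\in\B(p)$ and $E'\in\B(p')$ agree on $\{|k-x|\le R\}$, then
\begin{equation}\label{expdecay}
|(E\sd E')\cap B_3(x)|\le Ce^{-cR}.
\end{equation}
\end{proposition}
\begin{proof}
The ball $B$ misses $\Lambda(p)$ for $(F,p)$ near $(F_0,p_0)$. Let $\lambda$ be the constant in (H1). Take functions $\eta_j$ supported in balls of radius $r$, with $\sum\eta_j^2=1$ and $\sum|\nabla\eta_j|^2\le Cr^{-2}$. By \eqref{prod},
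\[
Q_E(f)\ge\sum_jQ_E(\eta_jf)-Cr^{-2}\int f^2 .
\]
Fix $r$ so that $Cr^{-2}\le\lambda/4$. By Proposition \ref{known}(b), for $(F,p)$ close to $(F_0,p_0)$ we have $Q_E(g)\ge\frac34\lambda\int g^2$ for all $E\in\B(p)$ and all $g$ supported in a ball of radius $r$. So (H1) holds with $\lambda/2$. Since $H$ is uniformly positive, also $Q_E(f)\ge\lambda'\|f\|_{H^1}^2$ for some $\lambda'>0$.

Let $\delta,\gamma>0$ be small, shrink the neighborhood according to Lemma \ref{local}, and assume, as we may, that $R$ is large. Set $R'=R-R_\delta$. By Lemma \ref{graph}, $E'=E[f]$ in $B_{R'}(x)$, with $|f|+|\nabla f|\le C\delta$. Let $\eta(y)=(e^{-\gamma|y-x|}-e^{-\gamma R'})_+$, so that $|\nabla\eta|\le\gamma(\eta+e^{-\gamma R'})$. By \eqref{prod} and \eqref{EL},
\begin{align*}
\lambda'\|\eta f\|^2_{H^1}&\le Q_E(f,\eta^2f)+C\int f^2|\nabla\eta|^2\\
&\le C(\delta+\gamma^2)\|\eta f\|_{H^1}^2+CR^2e^{-2\gamma R'} .
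\end{align*}
If $\delta$ and $\gamma$ are small in terms of $\lambda'$, the first term on the right is absorbed, and \eqref{expdecay} follows. Letting $R\to\infty$ gives (H2).
\end{proof}

\begin{theorem}\label{thmhyp}
For every integrand, the set of hyperbolic directions is open, and the following hold.
\begin{itemize}
\item[(i)] The union of the sets $\Lambda(p)$, over all totally irrational hyperbolic $p$, has Hausdorff dimension at most $d-1$.
\item[(ii)] If $p$ is hyperbolic and $|p\cdot k|\ge\gamma|k|^{-\tau}$ for some $\gamma,\tau>0$ and all $k\neq0$, then for $q$ near $p$
\[
0\le\p(q)-\nabla\p(p)\cdot q\le C\exp\big(-c\,|q-p|^{-1/(\tau+1)}\big).
\]
In particular $D^2\p=0$ at almost every hyperbolic direction.
\item[(iii)] The union of the faces $\partial\p(p)$, over all hyperbolic $p$ which are not rational, has Hausdorff dimension at most $d-2$.
\end{itemize}
\end{theorem}
\begin{proof}
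Openness is contained in Proposition \ref{expo}. It is enough to prove the rest for directions in the interior of a small closed ball $K$ on which that proposition applies. Let $R$ be a large integer and $Z_R=\Z^d\cap\overline B_R$.

For $q\in K$, let $u_q$ be a solution of the cell problem normalized by $u_q=0$ on $B$. The code of $\{u_q>s\}$ is $\{k:q\cdot k>s\}$. If $q$ is totally irrational, the code of any $E\in\B(q)$ is therefore cut out by an open or closed half-space. The number of subsets of $Z_R$ cut out by half-spaces is polynomial in $R$. By \eqref{expdecay} and Lemma \ref{graph}, the corresponding leaves lie, in $B_1$, within distance $Ce^{-cR}$ of polynomially many hypersurfaces of bounded geometry. This proves (i).

Next we approximate $\p$ by piecewise linear functions. Set $b(E)=\int_{\partial E}\vartheta F(x,\nu)$. By the coarea formula,
\[
\p(q)=\int_\R b(\{u_q>s\})\,ds .
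\]
Let $P\subset Z_R$. If $P$ is the trace on $Z_R$ of the code of some $E\in\B(q)$ with $q\in K$, choose one such $E$ and set $b_R(P)=b(E)$. Otherwise set $b_R(P)=0$. By \eqref{expdecay} and Lemma \ref{graph}, a different choice of $E$ changes this number by at most $Ce^{-cR}$. By Proposition \ref{known}(a), $b_R(\emptyset)=b_R(Z_R)=0$. Define
\[
\p_R(q):=\int_\R b_R(\{k\in Z_R:\ q\cdot k>s\})\,ds .
\]
Then $\p_R\to\p$ on $K$. If $Z_R=\{k_1,\dots,k_n\}$ is ordered so that $q\cdot k_1\ge\dots\ge q\cdot k_n$, then
\[
\p_R(q)=\sum_{i<n}b_R(\{k_1,\dots,k_i\})\;q\cdot(k_i-k_{i+1}).
\]
Thus $\p_R$ is continuous, and it is linear on each face of the arrangement $\mathcal A_R$ formed by the hyperplanes $k^\perp$, $0<|k|\le2R$.

The difference $\p_{R+1}-\p_R$ is given by the same formula on $Z_{R+1}$, with coefficients $b_{R+1}(P)-b_R(P\cap Z_R)$. On an open cell of $\mathcal A_{R+1}$ which meets $K$, all these sets $P$ are traces of codes, so the coefficients are $O(e^{-cR})$. Hence $\p_{R+1}-\p_R$ has Lipschitz constant at most $CR^{d+1}e^{-cR}$ on $K$. Summing, and decreasing $c$, we obtain
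\begin{equation}\label{lip}
\mathrm{Lip}_K(\p-\p_R)\le\eps_R:=Ce^{-cR}.
\end{equation}

If $p$ is as in (ii), no hyperplane of $\mathcal A_R$ meets the ball with center $p$ and radius $c'R^{-\tau-1}$, for a suitable $c'>0$. So $\p_R$ is linear on this ball. The estimate in (ii) follows from \eqref{lip}, with $R$ of order $|q-p|^{-1/(\tau+1)}$.

Finally, suppose that $p$ is not rational. Let $\Gamma$ be the face of $\mathcal A_R$ which contains $p$ in its relative interior, and let $T$ be its linear span. Since $T$ is a rational subspace containing $p$, we have $\dim T\ge2$. Write $\p_R(q)=\xi_\Gamma\cdot q$ on $\Gamma$, with $\xi_\Gamma\in T$. If $\xi\in\partial\p(p)$, then \eqref{lip} gives $(\xi-\xi_\Gamma)\cdot y\le\eps_R|y|$ for all $y\in T$. Hence $\xi$ lies within distance $\eps_R$ of $\xi_\Gamma+T^\perp$, an affine space of dimension at most $d-2$. The number of faces is polynomial in $R$, and $W$ is bounded. So all such $\xi$ are covered by $CR^C\eps_R^{2-d}$ balls of radius $\eps_R$, which proves (iii).
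\end{proof}

For a rational hyperbolic direction, the face $\partial\p(p)$ has dimension $d-1$ by \cite[Th.~5.1]{CGN}. By (iii), these facets cover the part of $\partial W$ with hyperbolic normals, up to a set of dimension $d-2$.

\section{Generic media}\label{secmain}

We fix an integrand $F$, and denote by $\mathcal P$ the space of smooth positive functions on $\T$, with the $C^\infty$ topology. Besides Baire category we use the following random weights. Let $(V_j)$ be a sequence of smooth functions which is dense in $C^1(\T)$. Let $c_j>0$ be such that $\sum c_j\|V_j\|_{C^m}<\infty$ for every $m$ and $\sum c_j\|V_j\|_\infty<1$. We set
\[
a_\omega:=1+\sum_jc_j\omega_jV_j\in\mathcal P ,
\]
where the $\omega_j$ are independent and uniformly distributed in $[-1,1]$.

\begin{theorem}\label{main}
Let $d\in\{2,3\}$ and let $\mu$ be a finite Borel measure on $\Sp$ carried by $\D$, for instance the surface measure. There is a residual set $\mathcal O\subset\mathcal P$ such that, for every $a\in\mathcal O$ and for the integrand $aF$, $\mu$-almost every direction is either foliated or hyperbolic. Moreover $a_\omega\in\mathcal O$ almost surely.
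\end{theorem}

\begin{proof}
Let $\mathcal O$ be the set of weights with the stated property. By \eqref{cell}, $\p_{aF}(p)$ is a minimum of linear functions of $a$, and it is continuous in $(a,p)$. Fix $p$, $j$ and all the $\omega_i$ with $i\ne j$. The function $\omega_j\mapsto\p_{a_\omega F}(p)$ is concave, so it has a second order expansion at almost every point. At such a point, $V_j/a_\omega$ is tame at $p$ for the integrand $a_\omega F$. The functions $V_j/a_\omega$ are dense in $C^1(\T)$. By Fubini's theorem, almost surely, $\mu$-almost every $p$ is nondegenerate. Theorem \ref{criterion} then shows that $a_\omega\in\mathcal O$ almost surely.

Applying this to $aF$ in place of $F$, with arbitrarily small coefficients $c_j$, we see that $\mathcal O$ is dense in $\mathcal P$. It remains to show that it is a $G_\delta$ set. In the metrizable space $\mathcal P\times\Sp$, the pairs $(a,p)$ with a gap form an open set, and so do the hyperbolic pairs, by Proposition \ref{expo}. Hence the pairs which have a gap and are not hyperbolic form a countable union of closed sets $Y_i$. Since $\Sp$ is compact, the functions
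\[
a\mapsto\mu(\{p:\ (a,p)\in Y_i\})
\]
are upper semicontinuous. The set $\mathcal O$ is the intersection of their zero sets, and is therefore a $G_\delta$.
\end{proof}

If $d=2$, one may take for $\mu$ the Dirac mass at any irrational direction, Liouville or not. For the surface measure, Theorem \ref{thmhyp} gives the following second order counterpart of \cite[Th.~5.1]{CGN}.

\begin{corollary}\label{cor}
For a residual set of weights, and almost surely for $a_\omega$, almost every direction $p$ which has a gap satisfies $|\Lambda(p)|=0$ and $D^2\p(p)=0$.
\end{corollary}

A null set of directions may correspond to a large part of $\partial W$, as the rational directions do. We therefore also prove a statement for almost every point of $\partial W$.

\begin{theorem}\label{stair}
Almost surely, the Wulff shape $W$ of $a_\omega F$ has the following property. If $d=2$, then $\mathcal H^1$-almost every point of $\partial W$ has a normal which is rational or foliated. If $d=3$, then $\mathcal H^2$-almost every point of $\partial W$ has a normal which is rational, foliated, or outside $\D$.
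\end{theorem}
\begin{proof}
For $\theta\in\Sp$ let
\[
r_\omega(\theta):=\min\{\p_{a_\omega F}(q):\ q\cdot\theta=1\}.
\]
This is the radial function of $W$, and $\theta\mapsto r_\omega(\theta)\theta$ is a bi-Lipschitz map onto $\partial W$. Again, $r_\omega(\theta)$ is concave in each $\omega_j$. So almost surely, for almost every $\theta$ and for every $j$, its symmetric second difference in $\omega_j$ with step $\eps$ is $O(\eps^2)$.

Let $p$ be an outer normal to $W$ at $r_\omega(\theta)\theta$, normalized by $p\cdot\theta=1$. Then $\p_{a_{\omega'}F}(p)\ge r_{\omega'}(\theta)$ for all $\omega'$, with equality for $\omega'=\omega$. Hence \eqref{tame} holds for all the functions $V_j/a_\omega$, and $p$ is nondegenerate. If $p/|p|\in\D$, Theorem \ref{criterion} shows that it is foliated or hyperbolic. By Theorem \ref{thmhyp}(iii), the second case occurs only on an $\HH$-null subset of $\partial W$. For $d=2$, every direction outside $\D$ is rational, by Lemma \ref{arith}.
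\end{proof}

\section{Some examples}\label{secex}

Both alternatives of Theorem \ref{main} occur robustly. Let $F(x,\nu)=|\nu|$. If $a$ is smoothly close to $1$, Moser's theorem \cite{Mo} provides a foliation in any prescribed Diophantine direction. In the opposite regime, following Bangert \cite{Ba}, let $a$ be equal to a large constant $K$ on $B_{1/4}+\Z^d$ and to $1$ outside $B_{1/3}+\Z^d$. If the boundary of a Class A minimizer met $B_{1/8}$, the density estimates for the perimeter would give it an energy at least $cK$ in $B_{1/4}$. Filling in the ball $B_{2/5}$ costs a bounded amount, so this is impossible for large $K$. Thus every direction has a gap, and by compactness of $\Sp$ the same holds for all nearby weights.

For a generic weight in this open set, the hyperbolic directions form an open set of full measure. The stable norm is then strictly convex by \cite[Th.~5.2]{CGN}, although $D^2\p=0$ almost everywhere. If $d=2$, a small random perturbation of $a$ almost surely has a Wulff shape whose perimeter is the sum of the lengths of its rational edges.

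We leave three questions open. We do not know whether the dichotomy of Theorem \ref{main} holds for every smooth medium. For $d=3$, we have not excluded that the non-rational directions outside $\D$ carry a positive part of the area of $\partial W$. Finally, for $d\ge4$ the recurrence frequency $R^{1-d}$ is too small for Lemma \ref{paste}, even when the leaves are smooth.

\appendix
\section{Good scales}\label{app}

\begin{lemma}\label{arith}
Almost every $p\in\Sp$ satisfies $|p\cdot k|\ge\gamma|k|^{-21/10}$ for some $\gamma>0$ and all $k\ne0$, and hence belongs to $\D$. If $d=2$, every irrational unit vector belongs to $\D$.
\end{lemma}
\begin{proof}
The set $\{p\in\Sp:|p\cdot k|\le|k|^{-21/10}\}$ has measure at most $C|k|^{-31/10}$, which is summable over $\Z^d\setminus\{0\}$.  The first claim follows from the Borel--Cantelli lemma and from $21/10<17/8$.

Let $d=2$ and let $p$ be irrational. The function $m(r)=\min\{|p\cdot k|:0<|k|\le r\}$ is a positive nonincreasing step function which tends to $0$. Let $r>1$ be a point where it jumps. Let $k'$ realize $m(r)$, and let $k$, with $|k|<r$, realize $m(r^-)$. Then $|k'|=r>|k|$ and $|p\cdot k'|<|p\cdot k|$, so $k$ and $k'$ are not parallel. Therefore
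\[
1\le|\det(k,k')|\le2r\,m(r^-).
\]
With $R=r/8$ we get $m(4R)\ge1/(16R)$, so $R$ is a good scale when $r$ is large.
\end{proof}

\end{document}
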